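\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbf E}
\newcommand{\prob}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ord}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ntr}{\overline{\operatorname{tr}}\,}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Spin Glass Order for Random Two-Body Hamiltonians and Absence of
the Sachdev--Ye Liquid at Finite $M$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ quantum $SU(M)$ spins in a symmetric representation, with
independent Gaussian couplings between all pairs. When each pair interacts
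through a generic Gaussian matrix, we prove Edwards--Anderson order at low
temperature for every $M$. This covers the random two-body Hamiltonian on
qudits of any dimension. For the isotropic couplings of Sachdev and Ye, we
prove that at every finite $M$ the $SU(M)$ symmetry is broken at low
temperature, by spin glass order or by nematic order. So the spin liquid
found at $M=\infty$ does not survive. We first derive the Bray--Moore
one-site equation, at any temperature, from the absence of order. We then
read this equation as a long-range loop model on a circle, and show that
the susceptibility of its solutions diverges as the temperature goes to
zero.
\end{abstract}

\section{Introduction}
\subsection{Background}
A classical magnet with random couplings between all pairs of spins freezes
when it is cooled. For quantum spins this is not clear, because quantum
fluctuations might keep the system in a liquid state down to zero
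temperature. Bray and Moore \cite{BM} raised the question for Heisenberg
spins. Sachdev and Ye \cite{SY} strengthened the fluctuations by replacing
$SU(2)$ with $SU(M)$, and found a gapless spin liquid in the limit
$M\to\infty$. Their solution is the ancestor of the SYK model.

\subsection{The models: definitions and known results}
Fix integers $M\ge2$ and $\ell\ge1$, and put $m=M^2-1$. Let $t^1,\dots,t^m$
be an orthonormal basis of the traceless Hermitian $M\times M$ matrices.
Let $T^a$ be the action of $t^a$ on the one-site space
$\operatorname{Sym}^\ell(\C^M)$. The Hamiltonian on $N$ sites is
\begin{equation}\label{ham}
H=-\frac1{\sqrt N}\sum_{i<j}\sum_{a,b}G_{ij}^{ab}\,T_i^aT_j^b ,
\end{equation}
where the $G_{ij}$ are i.i.d.\ real centered Gaussian $m\times m$ matrices.
We set $G_{ji}=G_{ij}^{\mathsf T}$ and $\Gamma^{ab,cd}=\E\,G^{ab}G^{cd}$.

\begin{definition}
In the {\em generic model} the entries of $G_{ij}$ are independent with
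variance $1/m$. In the {\em Sachdev--Ye model} $G_{ij}$ is a standard
Gaussian multiple of the identity matrix $I$.
\end{definition}

For $\ell=1$, each term of the generic model is a GUE matrix on
$\C^M\otimes\C^M$ with its partial traces removed.

We write $\rho=e^{-\beta H}/\Tr e^{-\beta H}$, $\av B=\Tr\rho B$ and
$B(\tau)=e^{\tau H}Be^{-\tau H}$. The symbol $\ord$ arranges a product in
decreasing order of the times $\tau\in[0,\beta)$. With $X^{ab}=T_1^aT_2^b$,
define
\begin{align*}
q_N&=\sum_{a,b}\E\av{X^{ab}}^2,\\
\nu_N&=\frac1\beta\int_0^\beta\sum_{a,b}
\E\Big\langle X^{ab}(\tau)\Big(X^{ba}-\frac1mX^{ab}\Big)\Big\rangle\,d\tau .
\end{align*}
The first is the Edwards--Anderson order parameter. The second is a
{\em nematic} order parameter: it is the correlation, between two different
sites, of the traceless part of the tensor $T^a(\tau)T^b(0)$. Both vanish
as $N\to\infty$ in an $SU(M)$-symmetric paramagnet or spin liquid.

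For $M=2$, spin glass order was predicted in \cite{BM} and is seen
numerically \cite{GR}. Expansions around $M=\infty$ predict that it appears
at every finite $M$, at a temperature which can be exponentially small in
$\sqrt M$ \cite{GPS,CHS}.

Rigorous results are fewer. Leschke, Manai, Ruder and Warzel \cite{LMRW}
proved spin glass order for the Sherrington--Kirkpatrick model in a weak
transverse field, where the random couplings commute with each other.
Baldwin and Swingle \cite{BS} showed that the quenched and annealed free
energies of bosonic models of this kind differ at low temperature. This
does not by itself bound $q_N$ from below. For the generic model on qubits,
see \cite{ES} for the density of states and \cite{Mo} for the entanglement
of low energy states.

\subsection{Goals}
The problem we address is whether a finite value of $M$ can be large enough
to keep \eqref{ham} liquid at all positive temperatures. The models have no
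small parameter, and for large $M$ they are far from any classical limit.

\subsection{Behavior at low temperature}
Our main result is the following.

\begin{theorem}\label{main}
For every $M\ge2$ and $\ell\ge1$ there is $\beta_0<\infty$ such that for
every $\beta\ge\beta_0$:
\\(I) In the generic model, $\liminf_{N\to\infty}q_N>0$.
\\(II) In the Sachdev--Ye model,
$\liminf_{N\to\infty}\,(q_N+|\nu_N|)>0$.
\\One can take $\beta_0=\exp\exp(C(M+\ell)^2)$, with $C$ universal.
\end{theorem}

Part (II) rules out the symmetric spin liquid. It falls short of the full
prediction for the Sachdev--Ye model, since it does not exclude a phase
with nematic order only. We return to this in Section \ref{problems}.

\subsection{The one-site equation}
Let $\ntr$ be the normalized trace on the one-site space. By $T^a_\tau$ we
mean the matrix $T^a$ with a label $\tau$, which serves only for ordering.
For a bounded $\beta$-periodic matrix function $D$ and a product $X$ of
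labelled matrices, put
\begin{multline*}
\ZZ_D[X]=\sum_{n\ge0}\frac1{2^nn!}\sum_{\vec a,\vec b}
\int_{[0,\beta)^{2n}}d\vec\tau\,d\vec\tau\,'
\prod_{k=1}^nD^{a_kb_k}(\tau_k-\tau_k')\\
\times\ntr\ord\Big[X\prod_{k=1}^nT^{a_k}_{\tau_k}T^{b_k}_{\tau'_k}\Big].
\end{multline*}
This describes one spin in a Gaussian bath with covariance $D$. The next
definition is the self-consistency condition of \cite{BM}.

\begin{definition}
A {\em solution of the one-site equation} is a bounded, even,
$\beta$-periodic function $Q\ge0$, non-increasing on $(0,\beta/2]$, such
that for all $a,b$ and almost all $\tau,\tau'$,
\begin{equation}\label{onesite}
\delta_{ab}\,Q(\tau-\tau')\,\ZZ_{QI}[1]=\ZZ_{QI}[T^a_\tau T^b_{\tau'}].
\end{equation}
Its {\em susceptibility} is $\chi=\int_0^\beta Q$.
\end{definition}

\begin{theorem}\label{cavity}
Fix any $\beta>0$. Assume that $q_N\to0$ along a subsequence. In the
Sachdev--Ye model assume also that $\nu_N\to0$ along it. Then the one-site
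equation has a solution with $\chi\le2$.
\end{theorem}

\begin{theorem}\label{loops}
There is a universal $C$ such that if $K\ge\ell$ and
$\beta\ge\exp\exp(CK^2)$, then every solution of the one-site equation has
$M\chi>K$.
\end{theorem}

Theorem \ref{main} follows from these two by taking $K=\max(2M,\ell)$.

The main difficulty in Theorem \ref{cavity} is to show that the field felt
by one spin is Gaussian. For this, spins at different sites and different
times have to commute in the limit. We prove that they do in Section
\ref{commute}, and we prove Theorem \ref{cavity} in Section \ref{cavproof}.
Theorem \ref{loops} is proved in Section \ref{loopproof}, which can be read
independently of Sections \ref{commute} and \ref{cavproof}.

\section{The commutation proof}\label{commute}

In this section and the next, constants may depend on $M$, $\ell$ and
$\beta$. Nothing in this section assumes that $q_N\to0$. All of it holds,
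with the same proofs, for the system obtained from \eqref{ham} by deleting
site $N$.

Let $y=\rho^{1/2}$, $\LL B=[H,B]$ and $\alpha_z(B)=e^{izH}Be^{-izH}$. The
Hilbert--Schmidt norm is $\|\cdot\|_2$. If $\re s_k\ge0$ and $\sum s_k=1$,
then by H\"older's inequality for Schatten norms
\begin{equation}\label{holder}
|\Tr B_1\rho^{s_1}\cdots B_n\rho^{s_n}|\le\|B_1\|\cdots\|B_n\|.
\end{equation}
If $0<s\le\min(\frac12,\re s_1)$, the factor $\|B_1\|$ can be replaced by
\begin{equation}\label{interp}
\|B_1\rho^s\|_{1/s}\le\|B_1\|^{1-2s}\|B_1y\|_2^{2s},
\end{equation}
where the inequality is complex interpolation. Finally, if $B^*=\pm B$ then
\begin{equation}\label{strip}
\|\alpha_z(B)y\|_2\le\|By\|_2\qquad\text{on }
\Sigma=\{0\le\im z\le\beta/2\},
\end{equation}
since the left side is convex in $\im z$, and equality holds on both edges.

We need two lemmas. The first is proved in Appendix \ref{app}.

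\begin{lemma}\label{moments}
Let $B$ be a one-site operator with $\|B\|\le1$.
\\(A) For every $n\ge1$,
$\limsup_N\E\|(\LL^nB_1)y\|_2^2\le(Cn)^{4n}$.
\\(B) For every $n\ge0$, the operator $O_n=N^{-1}\sum_jB_j\LL^nB_j$
satisfies $\E\av{[O_n^*,\LL O_n]}\to0$.
\end{lemma}

From now on $A$ and $B$ are Hermitian one-site operators of norm at most
$1$.

\begin{lemma}\label{static}
Let
$k_N(t)=\E\Tr\big(A_1yA_1\,\alpha_t(B_2)\,y\,\alpha_t(B_2)\big)$.
Then $k_N(t)-k_N(0)\to0$ for every $t\in\R$.
\end{lemma}

\begin{proof}
Fix $t$, and for $z\in\Sigma$ let
\[
g_N(z)=\frac1{N^2}\sum_{i,j}\E\Tr\Big(A_iyA_i\,
(\alpha_t-\mathrm{id})\big(B_j\alpha_z(B_j)\big)\,y\Big).
\]
Since $\alpha_{i\beta/2}(B)y=yB$, we have
$g_N(i\beta/2)=k_N(t)-k_N(0)+O(1/N)$. By \eqref{strip} and Lemma
\ref{moments}(A), the analytic functions $g_N$ are uniformly bounded and
uniformly Lipschitz on $\Sigma$. So it is enough to show that every
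subsequential limit $g$ is zero.

For an operator $O$, let $\mu_O$ be the spectral measure of the
Hilbert--Schmidt vector $Oy$ with respect to $\LL$. Then
\begin{align*}
\|(\alpha_t(O)-O)y\|_2^2&=\int|e^{it\omega}-1|^2\,d\mu_O\\
&\le C_t\int\omega(1-e^{-\beta\omega})\,d\mu_O=C_t\av{[O^*,\LL O]}.
\end{align*}
By Lemma \ref{moments}(B), it follows that $g_N^{(n)}(0)\to0$ for every
$n\ge0$. By Lemma \ref{moments}(A),
$\limsup_N\sup_{\R}|g_N^{(n)}|\le2(Cn)^{2n}$. Taylor's formula now gives
\[
|g(s)|\le2(Cn)^{2n}|s|^n/n!\le2(C'n|s|)^n
\qquad(s\in\R,\ n\ge1).
\]
Taking $n=\lfloor1/(eC'|s|)\rfloor$, we get $|g(s)|\le Ce^{-c/|s|}$ for
small $s$. Thus $\log|g|$ is not integrable near $0$ on the boundary of
$\Sigma$. A bounded analytic function with this property vanishes
identically.
\end{proof}

The proof of the next theorem uses the analytic function and the
Cauchy--Schwarz step from the chaos bound of Maldacena, Shenker and
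Stanford \cite{MSS}. We combine them with Hopf's boundary lemma.

\begin{theorem}\label{comm}
Let $t\in\R$ and $W=[A_1,\alpha_t(B_2)]$. Then $\E\Tr(W^*yWy)\to0$.
\end{theorem}

\begin{proof}
For $z\in\Sigma$ let $f_N(z)=\E\Tr\big[(A_1\alpha_z(B_2)y)^2\big]$. By
\eqref{strip} and Lemma \ref{moments}(A), the functions $f_N$, $f_N'$ and
$f_N''$ are uniformly bounded on $\Sigma$. Pass to a subsequence along which
$f_N\to f$ locally uniformly. Let $k=f(0)=\lim k_N(0)$.

Put $X=A_1\alpha_t(B_2)$, so that $W=X-X^*$. Then
\[
f_N(t)=\E\Tr(XyXy),\qquad f_N(t+i\beta/2)=\E\Tr(X^*yX^*y),
\]
and $k_N(t)=\E\Tr(X^*yXy)$. The form $(U,V)\mapsto\Tr(U^*yVy)$ is an inner
product in which $U$ and $U^*$ have the same norm. So both values of $f_N$
are at most $k_N(t)$ in modulus, and
\begin{equation}\label{defect}
k_N(t)-\re f_N(t)=\tfrac12\,\E\Tr(W^*yWy).
\end{equation}
By Lemma \ref{static}, $|f|\le k$ on both edges of $\Sigma$, hence on all
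of $\Sigma$. Therefore $u=k-\re f$ is harmonic and non-negative.

Let $\dot B=i\LL B_2$, which is Hermitian. Then
$f_N'(0)=2\E\Tr(A_1\dot B\,y\,A_1B_2\,y)$. Here $A_1B_2$ is Hermitian, and
$A_1\dot B$ is Hermitian up to $\frac12[A_1,\dot B]$. This commutator
involves only the coupling $G_{12}$, so its expected norm is
$O(N^{-1/2})$. As $\Tr(UyVy)$ is real for Hermitian $U$ and $V$, we get
$\im f_N'(0)\to0$. Hence $u(i\tau)=O(\tau^2)$ as $\tau\downarrow0$.

A positive harmonic function on the interior of $\Sigma$ satisfies
$u(i\tau)\ge c\tau$ for small $\tau$. So $u\equiv0$, and \eqref{defect}
finishes the proof.
\end{proof}

We now turn Theorem \ref{comm} into a factorization of correlation
functions. We will use the following standard consequence of bounded
relative entropy.

\begin{lemma}\label{entropy}
Let $\sigma_N,\rho_N$ be random density matrices with
$\sup_N\E S(\sigma_N\|\rho_N)<\infty$, and let $0\le Y_N\le1$ be random
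operators. If $\E\Tr\rho_NY_N\to0$, then $\E\Tr\sigma_NY_N\to0$.
\end{lemma}

\begin{proof}
By the Gibbs variational principle and the Golden--Thompson inequality,
\[
\lambda\Tr\sigma Y\le S(\sigma\|\rho)+\log\Tr\rho e^{\lambda Y}
\le S(\sigma\|\rho)+(e^\lambda-1)\Tr\rho Y.
\]
Take expectations, and let $N\to\infty$ and then $\lambda\to\infty$.
\end{proof}

\begin{definition}
A {\em kernel} is a $\beta$-periodic matrix function with
$R(\tau)=\int e^{-\tau\omega}\mu(d\omega)$ for $0<\tau<\beta$. Here $\mu$ is
a measure with values in the positive semidefinite $m\times m$ matrices,
$\mu^{aa}(\R)\le\ell^2$, and
$\mu(-d\omega)=e^{-\beta\omega}\mu(d\omega)^{\mathsf T}$.

A {\em pair product} is an expression
$Y=\prod_{j=1}^pT_j^{a_j}(\tau_j)T_j^{b_j}(\tau_j')$ with
$\tau_j\ne\tau_j'$. We write
$Y(R)=\prod_jR^{a_jb_j}(\tau_j-\tau_j')$.
\end{definition}

The entries of a kernel are bounded by $\ell^2$, and $R(\tau)$ is
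Hermitian. The function $\Tr R$ is non-negative, even, and convex on
$(0,\beta)$. In particular it is non-increasing on $(0,\beta/2]$.

The next lemma is a de Finetti argument in the style of St{\o}rmer
\cite{St}.

\begin{lemma}\label{mixture}
Let $0\le w_N\le1$ be functions of the couplings which are invariant under
permutations of the sites. Every subsequence has a further subsequence, and
a finite measure $\pi$ on kernels, such that for every pair product $Y$,
\[
\E\big[w_N\av{\ord Y}\big]\longrightarrow\int Y(R)\,\pi(dR).
\]
\end{lemma}

\begin{proof}
A {\em word} is a finite product of operators $\alpha_t(T_j^a)$ with real
$t$. Let $\varphi_N=\E[w_N\av\cdot]$.

We claim that the value of $\varphi_N$ on a word is equicontinuous in the
times. Let $U=\alpha_t(v_j)$, where $v$ is a one-site unitary. Then
$S(U\rho U^*\|\rho)=\beta\av{v_j^*\LL v_j}$, which has bounded expectation by
Lemma \ref{moments}(A). By Lemma \ref{entropy}, if $X_N$ is bounded and
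$\E\|X_Ny\|_2^2\to0$, the same is true of $X_NU$, even when $t$ depends on
$N$. Each $T^a$ is a linear combination of unitaries, so by iteration we may
multiply $X_N$ on the right by any word of fixed length. The claim follows
on taking $X_N=\alpha_{t_N}(T_j^a)-\alpha_{t_N'}(T_j^a)$ with
$t_N-t_N'\to0$.

Along a subsequence, then, $\varphi_N\to\varphi$ on all words. Let
$\mathcal M$ be the von Neumann algebra generated by the words in the GNS
representation of $\varphi$, with cyclic vector $\Omega$. The functional
$\varphi$ is invariant under permutations of the sites, and it inherits the
KMS condition for $\alpha_t$. We use three standard facts about KMS states
\cite[Section 5.3]{BR}: the vector $\Omega$ is separating for $\mathcal M$;
the dynamics fixes the center of $\mathcal M$ pointwise; and
$\varphi(z\,\cdot)$ is KMS for every central $z\ge0$.

For $W$ as in Theorem \ref{comm} and the modular operator $\Delta$,
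\[
\|\Delta^{1/4}W\Omega\|^2=\lim\E[w_N\Tr(W^*yWy)]=0.
\]
So $W=0$ in $\mathcal M$. That is, operators at different sites commute at
all times.

Let $x_j=\alpha_t(T_j^a)\alpha_{t'}(T_j^b)$. The inner product of
$x_i\Omega$ and $x_j\Omega$ is the same for all $i\ne j$, so the Ces\`aro
means of these vectors converge. As $\Omega$ is separating, the Ces\`aro
means of the $x_j$ converge strongly. The limit commutes with all words. It
is therefore central and fixed by the dynamics, and we can write it as
$\hat R^{ab}(t-t')$.

These limits generate an abelian algebra $L^\infty(\pi)$, on which
$\varphi$ is integration against $\pi$. For $z\ge0$ in this algebra,
$\varphi(z\hat R^{ab}(t))=\varphi(z\,\alpha_t(T_1^a)T_1^b)$ is a positive
definite matrix function of $t$ which satisfies the KMS condition. By
Bochner's theorem and disintegration,
$\hat R(t)=\int e^{-it\omega}\mu(d\omega)$, where $\pi$-a.e.\ $\mu$ is as in
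the definition of a kernel.

Consider a word in which each of the sites $1,\dots,p$ appears twice, first
at time $t_j$ and then at time $t_j'$. Sorting it by sites and averaging
over the site labels, we find that its $\varphi$-value is
$\int\prod_j\hat R^{a_jb_j}(t_j-t_j')\,d\pi$. Now order the letters as in
$\ord Y$, and take the times $t_j=-\zeta\tau_j$ and $t_j'=-\zeta\tau_j'$.
Both this integral and the $\varphi_N$-value of the word are analytic in a
strip $0<\im\zeta<1+\epsilon$. They are uniformly bounded there, by
\eqref{holder}. Their difference tends to $0$ for real $\zeta$, and so, by
the two-constants theorem, at $\zeta=i$.
\end{proof}

\section{The cavity proof}\label{cavproof}

In this section we prove Theorem \ref{cavity}. We work along its
subsequence, and refine it when needed. Let $\pi$ be the probability measure
given by Lemma \ref{mixture} with $w_N=1$. For a kernel $R$ let
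\[
D^{ac}=\sum_{b,d}\Gamma^{ab,cd}R^{bd},\qquad Q=\frac1m\Tr R .
\]
Thus $D=QI$ in the generic model, and $D=R$ in the Sachdev--Ye model.

\begin{lemma}\label{selfcons}
For $\pi$-a.e.\ $R$ we have $\ZZ_D[1]>0$ and, for a.e.\ $\tau,\tau'$,
\[
R^{ab}(\tau-\tau')\,\ZZ_D[1]=\ZZ_D[T^a_\tau T^b_{\tau'}].
\]
\end{lemma}

\begin{proof}
Write $H=H'-\sum_aT_N^ah^a$, where
\[
h^a=N^{-1/2}\sum_{j<N}\sum_bG^{ab}_{Nj}T_j^b .
\]
Primes refer to the system $H'$ on $N-1$ sites. Let $X$ be either $1$ or
$T^a_\tau T^b_{\tau'}$, placed at site $N$, and let $Y$ be a pair product.
The Dyson expansion gives $\av{\ord XY}=F[X,Y]/F[1,1]$, where
\[
F[X,Y]=\sum_{n\ge0}\frac1{n!}\sum_{\vec a}\int_{[0,\beta)^n}
\ntr\ord\Big[X\prod_kT^{a_k}_{\tau_k}\Big]
\Big\langle\ord\,Y\prod_kh^{a_k}(\tau_k)\Big\rangle'd\vec\tau .
\]
Since the $T^a$ are traceless, the Peierls--Bogoliubov inequality gives
$F[1,1]\ge1$. Let $\bar F$ be the expectation of $F$ over the couplings
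$G_{Nj}$. By Wick's formula and \eqref{holder}, the $L^2$ norm of the $n$-th
term with respect to these couplings is at most $C^n\sqrt{(2n-1)!!}/n!$.
This bound is summable and does not depend on $N$ or $H'$, so we can treat
the terms one at a time.

\smallskip
{\em Step 1: the smaller system has no spin glass order.}
Let
\[
\epsilon_N^2=N^{-2}\sum_b\sum_{i,j<N}\big(\av{T_i^bT_j^b}'\big)^2
=\sum_b\Tr\big[(\rho'\otimes\rho')V_b^2\big],
\]
where $V_b=N^{-1}\sum_{j<N}T_j^b\otimes T_j^b$. We have
$\E\Tr[(\rho\otimes\rho)V_b^2]\le q_N+C/N\to0$. Let $\sigma$ be $\rho'$
tensored with the maximally mixed state at site $N$. Then
$S(\sigma\|\rho)=\log F[1,1]$, which has bounded expectation. Lemma
\ref{entropy}, applied to $\sigma\otimes\sigma$ and $\rho\otimes\rho$, gives
$\E\epsilon_N^2\to0$.

\smallskip
{\em Step 2: $\E|F-\bar F|^2\to0$.}
The variance of the $n$-th term over the $G_{Nj}$ is a sum over those Wick
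pairings in which some pair joins the term to its complex conjugate. Choose
such a pair. Fix all the times, all the Lie algebra indices, and the site
indices of the other pairs. What remains has the form
\[
\av{\ord\cdots V(\tau)\cdots}',\qquad V=N^{-1}\sum_{j<N}c_jT_j^b,
\]
with $|c_j|\le C_n$. Here $\|V\|\le C_n'$ and
$\av{V^*V}'\le C'_n\epsilon_N$. When the times are distinct, \eqref{interp}
bounds this expression by $C''_n\epsilon_N^s$, where $s>0$ depends only on
the times. Step 2 follows by dominated convergence.

\smallskip
{\em Step 3: the limit.}
Put $w_N=1/\bar F[1,1]\in(0,1]$. By Step 2,
\[
\E\av{\ord XY}=\E\big[w_N\bar F[X,Y]\big]+o(1).
\]
Apply Lemma \ref{mixture} to the system $H'$ with these weights, and call
the resulting measure $\pi'$. Expand $\bar F$ by Wick's formula. Up to an
error $O(1/N)$ in each term, the pairs sit on distinct sites which do not
occur in $Y$. So the terms are pair products, and we obtain
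\begin{align*}
\int Y(R)\,d\pi&=\int Y(R)\,\ZZ_D[1]\,d\pi',\\
\int Y(R)\,R^{ab}(\tau-\tau')\,d\pi
&=\int Y(R)\,\ZZ_D[T^a_\tau T^b_{\tau'}]\,d\pi'.
\end{align*}
The functions $Y(R)$ are bounded, are closed under products and complex
conjugation, and generate the $\sigma$-field. So the first line says that
$\pi=\ZZ_D[1]\,\pi'$. The second line and Fubini's theorem then give the
lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cavity}]
We first check that $R=QI$ for $\pi$-a.e.\ $R$. In the generic model
$D=QI$, so $\ZZ_D$ is $SU(M)$-invariant. The adjoint representation is
irreducible, so Lemma \ref{selfcons} gives $R=QI$. In the Sachdev--Ye model,
Lemma \ref{mixture} gives
\[
0=\lim\nu_N=\frac1\beta\int_0^\beta\!\!\int
\|R(\tau)-Q(\tau)I\|_2^2\,d\pi\,d\tau ,
\]
and the same conclusion holds. By Lemma \ref{selfcons}, in both models
$\pi$-a.e.\ $Q$ is a solution of the one-site equation.

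It remains to bound $\chi$. Consider the real symmetric $Nm\times Nm$
matrices
\[
\Xi_{ia,jb}=\int_0^\beta\av{T_i^a(\tau)T_j^b}\,d\tau,\qquad
J_{ia,jb}=N^{-1/2}G_{ij}^{ab}\,1_{\{i\ne j\}}.
\]
The matrix $\Xi$ is a Gram matrix for the Duhamel inner product, so
$\Tr J\Xi\le\|J\|\Tr\Xi$. In both models $\|J\|\to2$ in $L^1$, by the
standard result on the norm of a Gaussian Wigner matrix. Since
$N^{-1}\Tr\Xi$ is bounded,
\begin{equation}\label{upper}
\limsup N^{-1}\E\Tr J\Xi\le2m\int\chi\,d\pi .
\end{equation}
On the other hand, Gaussian integration by parts gives
\begin{multline*}
\frac{\E\Tr J\Xi}{N-1}=\sum_{a,b,c,d}\Gamma^{ab,cd}\,
\E\Big[\int_0^\beta\!\!\int_0^\beta
\av{\ord\,T_1^a(\tau)T_2^b(0)X^{cd}(\tau')}\,d\tau\,d\tau'\\
-\beta\,\Xi_{1a,2b}\av{X^{cd}}\Big].
\end{multline*}
The last term is $O(\sqrt{q_N})$. We have $\sum_{a,b}\Gamma^{ab,ab}=m$ in
both models, so by Lemma \ref{mixture} the right side tends to
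$m\int\chi^2\,d\pi$. With \eqref{upper} this gives
$\int\chi(\chi-2)\,d\pi\le0$. Hence $\chi\le2$ with positive
$\pi$-probability.
\end{proof}

\section{Long-range loops on a circle}\label{loopproof}

In this section we prove Theorem \ref{loops}. We use a loop representation
of the kind introduced for lattice spins by T\'oth \cite{To} and by Aizenman
and Nachtergaele \cite{ANa}. The count of long bonds passing over a point is
as in one-dimensional long-range percolation \cite{NS,AN}. The conserved
flux is the one familiar from random permutations of the line \cite{BiR}.

Let $Q$ be a solution of the one-site equation and put $P=MQ$. Take $\ell$
copies of $[0,\beta]$, and glue their top ends to their bottom ends by a
uniform permutation. The points of this space are written $(\tau,k)$, and
$\tau$ lives on the circle of length $\beta$. A {\em chord} is a pair of
points $(\tau,k),(\tau',k')$ with $\tau<\tau'$. Its {\em length} is the
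distance from $\tau$ to $\tau'$ on the circle. For each $k,k'$, place chords
by a Poisson process of intensity $Q(\tau-\tau')\,d\tau\,d\tau'$.

A {\em loop} is traced by moving forward in time, jumping to the other end
of each chord that we meet, and continuing forward. Every chord is traversed
twice, once in each direction. We call a chord {\em separating} if the two
traversals belong to different loops. Let $\prob$ be the law of the
permutation and the chords, reweighted by $M^{\#\text{loops}}$. We write
$x\leftrightarrow x'$ if $x$ and $x'$ lie on the same loop.

\begin{lemma}\label{rep}
(A) For almost all $\tau,\tau'$,
\[
P(\tau-\tau')=\sum_{k,k'}\prob\big((\tau,k)\leftrightarrow(\tau',k')\big)
\le\ell^2.
\]
(B) Under $\prob$, the pairs of times $\tau<\tau'$ of the separating chords
have intensity $P(\tau-\tau')^2$.
\\(C) The pairs of times of all chords have intensity at most
$\ell^2P(\tau-\tau')$. The joint intensity of two different chords is at
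most the product of these bounds.
\end{lemma}

\begin{proof}
The trace on $\operatorname{Sym}^\ell(\C^M)$ is the trace on
$(\C^M)^{\otimes\ell}$ against a uniform permutation, and $T^a$ is the sum
of $t^a$ over the $\ell$ factors. The completeness relation reads
\[
\sum_at^a_{xy}t^a_{zw}=\delta_{xw}\delta_{zy}-M^{-1}\delta_{xy}\delta_{zw}.
\]
Insert it in $\ZZ_{QI}$. The second terms sum to an exponential factor,
which is the same on both sides of \eqref{onesite}. Each first term is a
chord, and the trace of a chord configuration is $M^{\#\text{loops}}$.

Adding a chord splits a loop if its two ends were on that loop, and the new
chord is then separating. Otherwise it merges two loops and is not
separating. So the weight is multiplied by $M$ in the first case and by
$M^{-1}$ in the second. Summing \eqref{onesite} over $a=b$ therefore gives
\[
mQ(\tau-\tau')=(M-M^{-1})\sum_{k,k'}
\prob\big((\tau,k)\leftrightarrow(\tau',k')\big),
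\]
which is (A). By the Mecke formula for Poisson processes, the intensity in
(B) is $Q\cdot M\sum_{k,k'}\prob((\tau,k)\leftrightarrow(\tau',k'))=P^2$.
Part (C) follows from the same formula, since one chord multiplies the
weight by at most $M$.
\end{proof}

By (B), long separating chords are much rarer than long chords. The next
lemma shows that if they are too rare on a range of scales, then there is a
long loop.

\begin{lemma}\label{scale}
Let $K\ge\ell$ and assume that $\int_0^\beta P\le K$. Let $L_0\ge1$ and
$L=10^{10}K^{13}L_0^4$, and assume that $\beta\ge8L$. Then
\[
\int_{L_0}^LP(r)\,dr>\frac1{8K}.
\]
\end{lemma}

\begin{proof}
Suppose not. Since $P$ is even and non-increasing on $(0,\beta/2]$,
\begin{equation}\label{mono}
rP(r)\le K/2\quad(0<r\le\beta/2),\qquad
LP(L)\le2\int_{L_0}^LP\le\frac1{4K}.
\end{equation}
Call a chord {\em short} if its length is at most $L$, and {\em long}
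otherwise. A short chord {\em covers} the shorter arc between its two times.
The times of all chord ends cut the circle into closed arcs, which we call
{\em gaps}. Put $\delta=1/(768K^6L_0)$, and consider three events.

\smallskip
(i) {\em No long separating chord has an end in $[0,L]$.} By Lemma
\ref{rep}(B) and \eqref{mono}, the expected number of such ends is
$2L\int_L^{\beta/2}P^2\le KLP(L)\le1/4$.

(ii) {\em The set $U\subset[0,L]$ of times covered by a separating chord of
length in $(L_0,L]$ has measure at most $L/2$.} Here
$\E|U|\le L\int_{L_0}^LrP(r)^2\,dr\le L/16$.

(iii) {\em At most $L/(32L_0)$ gaps inside $[-L,2L]$ are shorter than
$\delta$.} The ends of such a gap belong to two chords or to a single one.
By Lemma \ref{rep}, the expected number of these gaps is at most
$3L(\ell^4K^2+\ell^4)\delta\le6K^6\delta L=L/(128L_0)$.

\smallskip
By Markov's inequality each event fails with probability at most $1/4$. So
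all three hold with probability at least $1/4$. Assume that they do.

For a loop $\gamma$ and a time $\tau$ which is not a chord end, define the
{\em flux}
\begin{align*}
\phi_\gamma(\tau)={}&\#\{k:(\tau,k)\in\gamma\}\\
&+\#\{\text{forward jumps of $\gamma$ along short chords covering }\tau\}\\
&-\#\{\text{backward jumps of $\gamma$ along short chords covering }\tau\}.
\end{align*}
The two traversals of a chord cancel, so $\sum_\gamma\phi_\gamma(\tau)=\ell$.
For the same reason, a chord which is not separating contributes nothing to
any $\phi_\gamma$.

If we draw each short jump along the arc that it covers, $\gamma$ becomes a
path on the circle which is continuous except at long jumps, and
$\phi_\gamma(\tau)$ is its net number of crossings of $\tau$. So
$\phi_\gamma$ can change only at an end of a long chord. There the arriving
loop loses one unit and the departing loop gains one. These are the same
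loop unless the chord is separating. By (i), every $\phi_\gamma$ is
therefore constant on $[0,L]$, and for some $\gamma$ this constant is not
zero.

Fix this $\gamma$. At almost every $\tau\in[0,L]\setminus U$, either
$\gamma$ is present, or $\tau$ is covered by a chord of length at most $L_0$
which $\gamma$ traverses. In both cases $\tau$ is within $L_0$ of a gap on
which $\gamma$ is present. By (ii) we can choose at least $L/(16L_0)$ such
times, at mutual distances at least $4L_0$. They give as many points of
$[-L_0,L+L_0]$, at mutual distances at least $2$, each lying in a gap on
which $\gamma$ is present. By (iii), at least $L/(32L_0)$ of these points
lie in gaps of length at least $\delta$. So $\gamma$ is present on a subset
of $[-L,2L]$ of measure at least $\delta L/(32L_0)$.

By Lemma \ref{rep}(A),
\[
3LK\ge\int_{-L}^{2L}\!\int_{-L}^{2L}P(\tau-\tau')\,d\tau\,d\tau'
\ge\frac14\Big(\frac{\delta L}{32L_0}\Big)^2 .
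\]
This gives $L\le12\cdot32^2\cdot768^2K^{13}L_0^4<8\cdot10^9K^{13}L_0^4$,
which contradicts the choice of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loops}]
Let $L_0=1$, $L_{k+1}=10^{10}K^{13}L_k^4$ and $n=\lceil4K^2\rceil$. Then
$8L_n\le\exp\exp(CK^2)$ for a universal $C$. Suppose that $\beta\ge8L_n$ and
$M\chi=\int_0^\beta P\le K$. By Lemma \ref{scale},
\[
\frac K2\ge\int_0^{\beta/2}P\ge\sum_{k=0}^{n-1}\int_{L_k}^{L_{k+1}}P
>\frac n{8K}\ge\frac K2,
\]
which is impossible.
\end{proof}

\section{Remarks and problems}\label{problems}

The assumption $\nu_N\to0$ was used once, to make the bath isotropic. For an
anisotropic bath we do not have the loop representation of Section
\ref{loopproof}.

\begin{question}
Can $\nu_N$ be removed from Theorem \ref{main}(II) for every $M$?
\end{question}

Theorem \ref{cavity} holds, with the same proof, for every representation of
$SU(M)$. In Section \ref{loopproof} we needed a symmetric representation,
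because otherwise the gluing permutation carries a sign.

\begin{question}
Does Theorem \ref{loops} hold for the antisymmetric representations studied
in \cite{CHS}?
\end{question}

Our bound on $\beta_0$ is surely far from the truth, and our lower bound on
the order parameter is not quantitative.

\begin{question}
How does the freezing temperature of the generic model depend on $M$? Is
$\liminf_Nq_N$ bounded away from zero as $\beta\to\infty$?
\end{question}

\appendix
\section{Proof of Lemma \ref{moments}}\label{app}

We start with a bound on derivatives. Let $V$ be any operator with
$\beta\|V\|\le1/4$, and let $Z=\Tr e^{-\beta H}$. The Dyson expansion and
\eqref{holder} give
\[
|\Tr Xe^{-\beta(H+V)}|\le e^{1/4}\|X\|Z,\qquad
|\Tr e^{-\beta(H+V)}|\ge(2-e^{1/4})Z .
\]
So if $X$ does not depend on the couplings, then by Cauchy's estimate on a
polydisc, every derivative of $\av X$ of order $u$ in the variables
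$G_{ij}^{ab}$ is bounded by
\begin{equation}\label{deriv}
2\|X\|\,(Cu/\sqrt N)^u .
\end{equation}

An {\em edge} $e$ is a pair of sites $i<j$ with indices $a,b$. Write
$G_e=G_{ij}^{ab}$ and $V_e=T_i^aT_j^b$. Then
\[
\LL^nB_j=(-1)^nN^{-n/2}\sum_{e_1,\dots,e_n}G_{e_1}\cdots G_{e_n}\,
[V_{e_n},\dots[V_{e_1},B_j]\dots].
\]
A term vanishes unless each edge meets the {\em root} $j$ or an earlier
edge. So the quantities that we have to bound are built from sums of the
form
\begin{equation}\label{sum}
N^{-p/2}\sum_{e_1,\dots,e_p}
\E\big[G_{e_1}\cdots G_{e_p}\av{X_{e_1,\dots,e_p}}\big],
\end{equation}
with deterministic operators of norm at most $C^p$.

Group the terms of \eqref{sum} by their {\em shape}, that is, up to
relabelling of the sites other than the roots. The number of shapes is
bounded independently of $N$. Suppose that a shape has $v$ sites other than
the roots, $u$ pairs of sites which occur exactly once, and $w$ pairs which
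occur more than once. Then $u+2w\le p$. Integrate by parts in the $u$
couplings which occur once. By \eqref{deriv}, the shape contributes
\begin{equation}\label{power}
O\big(N^{v-p/2-u/2}\big)=O\big(N^{v-u-w}\big).
\end{equation}

\smallskip
(A) Here $p=2n$, there is one root, and the graph is connected. So
$v\le u+w$. By \eqref{power}, a shape contributes in the limit only if its
graph is a tree and no pair occurs more than twice. List the $p$ edges of
such a shape in order. Each of them either repeats an earlier pair, or joins
an earlier site to a new one. So there are at most $(m^2(2p+1))^p$ such
shapes. The repeated pairs are independent, and each has
$\E|G_eG_{e'}|\le1$. By \eqref{deriv}, each shape contributes at most
$(Cp)^p$. The total is at most $(Cp)^{2p}$, as required.

\smallskip
(B) Write $O_n=N^{-1}\sum_jO_{n,j}$, so that
\[
\E\av{[O_n^*,\LL O_n]}=N^{-2}\sum_{i,j}\E\av{[O_{n,i}^*,\LL O_{n,j}]}.
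\]
Both $O_{n,i}^*$ and $\LL O_{n,j}$ expand into connected families of edges,
rooted at $i$ and at $j$ respectively. So each summand has the form
\eqref{sum}, with $p=2n+1$. For $i=j$ it is bounded, by \eqref{power}. For
$i\ne j$, the commutator of two terms vanishes unless their families share a
site. In that case the union is a connected graph which contains both roots,
so $v\le u+w-1$. By \eqref{power}, the summand is then $O(1/N)$. Hence the
whole sum is $O(1/N)$. \qed

\begin{thebibliography}{99}
\bibitem{ANa} M. Aizenman and B. Nachtergaele, Geometric aspects of quantum
spin states, {\em Comm. Math. Phys.} {\bf 164} (1994), 17--63.
\bibitem{AN} M. Aizenman and C. M. Newman, Discontinuity of the percolation
density in one dimensional $1/|x-y|^2$ percolation models, {\em Comm. Math.
Phys.} {\bf 107} (1986), 611--647.
\bibitem{BS} C. L. Baldwin and B. Swingle, Quenched vs annealed: glassiness
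from SK to SYK, {\em Phys. Rev. X} {\bf 10} (2020), 031026.
\bibitem{BiR} M. Biskup and T. Richthammer, Gibbs measures on permutations
over one-dimensional discrete point sets, {\em Ann. Appl. Probab.} {\bf 25}
(2015), 898--929.
\bibitem{BR} O. Bratteli and D. W. Robinson, {\em Operator Algebras and
Quantum Statistical Mechanics 2}, second edition, Springer, 1997.
\bibitem{BM} A. J. Bray and M. A. Moore, Replica theory of quantum spin
glasses, {\em J. Phys. C} {\bf 13} (1980), L655--L660.
\bibitem{CHS} M. Christos, F. M. Haehl and S. Sachdev, Spin liquid to spin
glass crossover in the random quantum Heisenberg magnet, arXiv:2110.00007.
\bibitem{ES} L. Erd\H{o}s and D. Schr\"oder, Phase transition in the density
of states of quantum spin glasses, {\em Math. Phys. Anal. Geom.} {\bf 17}
(2014), 441--464.
\bibitem{GPS} A. Georges, O. Parcollet and S. Sachdev, Quantum fluctuations
of a nearly critical Heisenberg spin glass, {\em Phys. Rev. B} {\bf 63}
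(2001), 134406.
\bibitem{GR} D. R. Grempel and M. J. Rozenberg, Solution of the quantum
Sherrington--Kirkpatrick model, arXiv:cond-mat/9707288.
\bibitem{LMRW} H. Leschke, C. Manai, R. Ruder and S. Warzel, Existence of
replica-symmetry breaking in quantum glasses, {\em Phys. Rev. Lett.}
{\bf 127} (2021), 207204.
\bibitem{MSS} J. Maldacena, S. H. Shenker and D. Stanford, A bound on chaos,
{\em J. High Energy Phys.} 2016, no.~8, 106.
\bibitem{Mo} J.-C. Mourrat, Extensive entanglement depth in the quantum
two-spin glass, arXiv:2612.48408.
\bibitem{NS} C. M. Newman and L. S. Schulman, One dimensional $1/|j-i|^s$
percolation models: the existence of a transition for $s\le2$, {\em Comm.
Math. Phys.} {\bf 104} (1986), 547--571.
\bibitem{SY} S. Sachdev and J. Ye, Gapless spin-fluid ground state in a
random quantum Heisenberg magnet, {\em Phys. Rev. Lett.} {\bf 70} (1993),
3339--3342.
\bibitem{St} E. St{\o}rmer, Symmetric states of infinite tensor products of
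$C^*$-algebras, {\em J. Funct. Anal.} {\bf 3} (1969), 48--68.
\bibitem{To} B. T\'oth, Improved lower bound on the thermodynamic pressure
of the spin $1/2$ Heisenberg ferromagnet, {\em Lett. Math. Phys.} {\bf 28}
(1993), 75--84.
\end{thebibliography}
\end{document}
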